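\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\newcommand{\sHom}{R\mathcal{H}om}
\newcommand{\Db}{\mathrm{D}^b}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
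\newcommand{\sG}{\mathcal{G}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\Xc}{X_{\mathrm{can}}}
\newcommand{\Wc}{W_{\mathrm{can}}}

\begin{document}

\title{The Barlow phantom is a complete birational invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the phantom category of the Barlow surface $S$ admits a Fourier--Mukai embedding into the derived category of a smooth projective surface $Y$ if and only if $Y$ is birational to $S$. In particular, it does not occur on any rational surface. The same holds for small deformations of $S$ and for the standard quasi-phantoms on Burniat surfaces and fake projective planes. These are cases of a theorem on orthogonal complements of exceptional sequences on minimal varieties of general type of any dimension. Nothing is assumed about the complement of the embedded category on $Y$. The proof compares Higgs objects on the total spaces of the two canonical bundles.
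\end{abstract}

\maketitle

\section{Introduction}\label{sIntro}

A nonzero admissible subcategory of the derived category $\Db(X)$ of a smooth complex projective variety is called a phantom if its Hochschild homology and its Grothendieck group vanish. It is called a quasi-phantom if the Grothendieck group is allowed to be finite. The first phantoms were found by B\"ohning, Graf von Bothmer, Katzarkov and Sosna \cite{BBKS} and by Gorchinskiy and Orlov \cite{GO}. The former authors constructed an exceptional sequence of line bundles on the Barlow surface $S_0$ of \cite{Barlow}. It extends to every small deformation $S$ of $S_0$ and gives a decomposition
\[
\Db(S)=\langle \sA_S, L_1,\dots,L_{11}\rangle .
\]
They showed that $\sA_S$ is a phantom for $S_0$ and for the generic determinantal Barlow surface near it.

Two expectations came with these examples. The first is that the moduli of the surface are stored in the phantom, since the category generated by the $L_i$ does not vary. A priori they could also be stored in the gluing between the two pieces, as Alexeev and Orlov point out for Burniat surfaces \cite{AO}. The second is that phantoms obstruct rationality where additive invariants fail to do so \cite[\S 8]{BBKS}. Krah \cite{Krah} has since found a phantom on a rational surface, so the mere presence of a phantom obstructs nothing. We show that both expectations are nevertheless correct for the Barlow phantom itself.

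\begin{theorem}\label{tBarlow}
Let $S$ be the Barlow surface or a sufficiently small deformation of it, and let $Y$ be any smooth projective surface. There is a fully faithful Fourier--Mukai functor $\sA_S\to\Db(Y)$ if and only if $Y$ is birational to $S$.

In particular, there is no such functor if $Y$ is rational. If $S'$ is another small deformation of $S_0$, there is such a functor $\sA_S\to\sA_{S'}$ only if $S\simeq S'$.
\end{theorem}

A functor on an admissible subcategory of $\Db(X)$ is called Fourier--Mukai if it is the restriction of an integral functor. By \cite{Toen} this means that it lifts to the dg enhancements.

The property of the $L_i$ that we use is the following. We write $F(m)=F\otimes\omega_X^{m}$.

\begin{definition}\label{dTaut}
An exceptional sequence $(E_1,\dots,E_r)$ of vector bundles on $X$ is \emph{taut} if:
\begin{itemize}
\item[(a)] $\Hom(E_i,E_j(-m))=0$ for all $i,j$ and $m\ge0$, unless $i=j$ and $m=0$;
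\item[(b)] $\Ext^1(E_i,E_j(-m))=0$ for all $i,j$ and $m\gg0$;
\item[(c)] the quiver with an arrow $i\to j$ whenever $\Ext^1(E_i,E_j(-m))\ne0$ for some $m\ge0$ has no loops or oriented cycles.
\end{itemize}
\end{definition}

\begin{theorem}\label{tMain}
Let $X$ be a smooth projective variety of dimension $n\ge2$ with $\omega_X$ nef and big. Let $\Db(X)=\langle\sA,E_1,\dots,E_r\rangle$ with $(E_1,\dots,E_r)$ taut. Let $Y$ be a smooth projective variety of dimension at most $n$. If there is a fully faithful Fourier--Mukai functor $\sA\to\Db(Y)$, then $Y$ is birational to $X$.
\end{theorem}

Let us compare this with earlier work. Bondal and Orlov \cite{BO} and Kawamata \cite{Kaw} recover a variety of general type, in general only birationally, from an equivalence of whole derived categories. Li, Nuer, Stellari and Zhao \cite{LNSZ} recover a general Enriques surface from the complement of ten line bundles, by extending an equivalence between two such complements. Kuznetsov \cite{KuzHeight} showed that certain quasi-phantoms have the same formal deformation spaces as their surfaces; tautness is a relative of his conditions on heights. Mattoo \cite{Mattoo} recovers the blow-down of Krah's surface from the phantom together with its embedding. Whether Krah's phantom alone determines its surface is asked in \cite[Problem 22]{JS}; that case is not covered here. Theorem \ref{tMain} concerns arbitrary embeddings into arbitrary $Y$. There is no equivalence to extend, and a priori the image of $\sA$ might not detect the points of $Y$ at all.

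The proof rests on the fact that a Higgs field $a\to a\otimes\omega$ on an object $a\in\sA$ can be described by the Serre functor of $\sA$ alone. A Higgs object of $\sA$ therefore has two spectral supports, one in the canonical bundle of $X$ and one in that of $Y$. This is set up in Section \ref{sNotation}. In Section \ref{sLefschetz} we show that the supports are related by a correspondence which assigns finitely many points on the side of $X$ to each point on the side of $Y$. Section \ref{sCurves} constructs Higgs objects whose support over $X$ is, away from the zero section, a prescribed curve. In Section \ref{sMumford} a differential form shows that the correspondence is nonempty and dominant. In Section \ref{sDegree} we let two curves collide and deduce that it has degree one. Section \ref{sBarlow} treats the examples, and Section \ref{sConj} lists what remains open.

Several tools are classical. The spectral construction is that of \cite{BNR}, and Higgs objects are modules over Keller's Calabi--Yau completion \cite{Keller}. Section \ref{sLefschetz} follows Grothendieck's approach to Lefschetz theorems \cite{SGA2}. Section \ref{sMumford} adapts Mumford's argument on zero-cycles \cite{Mum}, with forms built from Kodaira--Spencer classes as in \cite{Mukai,KM}.

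\section{Notation and spectral complexes}\label{sNotation}

We work over $\CC$, varieties are irreducible, and functors between derived categories are derived. Until the end of Section \ref{sDegree} we fix $X$, the $E_i$ and $\sA$ as in Theorem \ref{tMain}. We put $\sE=\langle E_1,\dots,E_r\rangle$, so that $\sA=\sE^\perp$ and $\sE={}^\perp\sA$. We also fix a smooth projective $Y$ of dimension exactly $n$ and a fully faithful Fourier--Mukai functor $\Phi_Y\colon\sA\to\Db(Y)$. It has both adjoints. The inclusion of $\sA$ in $\Db(X)$ is denoted by $\Phi_X$.

For $V\in\{X,Y\}$ let
\[
\pi\colon W_V=\Spec_V\bigoplus_{m\ge0}\omega_V^{-m}\longrightarrow V
\]
be the total space of $\omega_V$. Let $w$ be the tautological section of $\pi^*\omega_V$, let $z\colon V\to W_V$ be the zero section, and put $W_V^\circ=W_V\setminus V$. Twists by $\omega_V^m$ or its pull-back are written $(m)$. We abbreviate $W=W_X$, and put $Z^\circ=Z\cap W^\circ$ for $Z\subset W$.

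By the base point free theorem \cite[Thm.\ 3.3]{KoMo}, $\omega_X$ is the pull-back of an ample line bundle under the birational morphism $X\to\Xc$ to the canonical model. Let $\Wc$ be the complement of the vertex in $\Spec\bigoplus_m H^0(X,\omega_X^m)$. It is a $\CC^*$-bundle over $\Xc$. The functions $s/w^m$, $s\in H^0(X,\omega_X^m)$, define a morphism
\[
\gamma\colon W^\circ\longrightarrow\Wc ,
\]
which is the base change of $X\to\Xc$. Where $\gamma$ is an isomorphism we identify $p$ with $\gamma(p)$.

\begin{lemma}\label{lOff}
If $Z\subset W$ is closed and disjoint from $X$, then $\gamma(Z)$ is finite and $Z$ has codimension at least two.
\end{lemma}

\begin{proof}
The closure of $Z$ in the $\PP^1$-bundle compactifying $W$ is complete and lies in the complement of $X$. This complement is the total space of $\omega_X^{-1}$, on which the functions $s/w^m$ are regular. So they are locally constant on $Z$. The fibres of $\gamma$ have dimension at most $n-1$.
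\end{proof}

Let $\sT$ be the Serre functor of $\sA$ composed with the shift $[-n]$. For $V\in\{X,Y\}$ there is a canonical transformation of dg functors
\[
\varepsilon_V\colon\Phi_V(\sT a)\longrightarrow(\Phi_Va)(1).
\]
It induces isomorphisms $\RHom(a',\sT a)\simeq\RHom(\Phi_Va',(\Phi_Va)(1))$ compatible with Serre duality; both sides are dual to $\RHom(a,a')[n]$.

We also need families over a smooth affine variety $B$. Let $\sA_B\subset\Db(X\times B)$ be the right orthogonal of the pull-backs of the $E_i$. The functors $\Phi_V$, $\sT$ and the transformations $\varepsilon_V$ are given by kernels and morphisms of kernels. They therefore extend to $\sA_B$, compatibly with base change and with the same properties, cf.\ \cite{KuzBC}.

\begin{definition}
A \emph{Higgs object} over $B$ is a pair $H=(a,\varphi)$ with $a\in\sA_B$ and $\varphi\colon a\to\sT a$. Put $\varphi_V=\varepsilon_V\circ\Phi_V(\varphi)$. The \emph{spectral complex} of $H$ on $V$ is
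\[
H_V=\Cone\bigl(w-\pi^*\varphi_V\colon\ \pi^*(\Phi_Va)(-1)\to\pi^*\Phi_Va\bigr)\in\Db(W_V\times B).
\]
If $B$ is not mentioned, it is a point.
\end{definition}

\begin{proposition}\label{pSpectral}
\begin{enumerate}
\item We have $\pi_*H_V\simeq\Phi_Va$, with $w$ acting as $\varphi_V$. The support of $H_V$ is proper over $B$.
\item Every $F\in\Db(W\times B)$ with support proper over $B$ and with $\RHom(\pi^*E_i,F)=0$ for all $i$ is of the form $H_X$.
\item $\RHom(H_X,H'_X)\simeq\RHom(H_Y,H'_Y)$ as complexes of $\sO(B)$-modules.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The first statement follows from $\pi_*\pi^*M=\bigoplus_{m\ge0}M(-m)$. As $\pi$ is affine and $\pi_*H_V$ has coherent cohomology, the support is finite over $V\times B$.

(2) Take $a=\pi_*F\in\sA_B$. The action $a\to a(1)$ of $w$ is $\varphi_X$ for a unique $\varphi$. Then $F\simeq H_X$ by the Koszul resolution of the diagonal in $W\times_XW$.

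(3) Apply $\RHom(-,H'_V)$ to the cone defining $H_V$, and use (1) and $\varepsilon_V$. For both values of $V$ the result is the fibre of
\[
\RHom(a,a')\longrightarrow\RHom(a,\sT a'),\qquad f\longmapsto\varphi'\circ f-\sT(f)\circ\varphi .\qedhere
\]
\end{proof}

The support of $H_Y$ can be tested on $W$.

\begin{proposition}\label{pPoints}
To each point $q\in W_Y^\circ$ is canonically attached an object $\sM_q\in\Db(W)$ such that $z^*\sM_q\in\sE$ and, for every Higgs object $H$,
\[
q\in\Supp H_Y\iff\RHom(\sM_q,H_X)\ne0 .
\]
For $\lambda\in\CC^*$, the object $\sM_{\lambda q}$ is the image of $\sM_q$ under multiplication by $\lambda$ on $W$.
\end{proposition}

\begin{proof}
The point $q$ is a nonzero vector in the fibre of $\omega_Y$ at $y=\pi(q)$. It lies outside $\Supp H_Y$ if and only if
\begin{equation}\label{eTest}
\Hom^\bullet(\sO_y,\Phi_Ya)\to\Hom^\bullet(\sO_y,(\Phi_Ya)(1)),\qquad f\mapsto\varphi_Y\circ f-f\otimes q,
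\end{equation}
is bijective. Indeed, up to a shift, $\Hom^\bullet(\sO_y,-)$ computes the derived fibre at $y$.

Let $L,R\in\sA$ be the images of $\sO_y$ under the left and right adjoints of $\Phi_Y$. Let $u\colon R\to L$ correspond to the composite $\Phi_YR\to\sO_y\to\Phi_YL$. The source of \eqref{eTest} is $\Hom^\bullet(L,a)$. Its target is
\[
\Hom^\bullet(\Phi_YR,(\Phi_Ya)(1))\simeq\Hom^\bullet(R,\sT a)\simeq\Hom^\bullet_X(R(-1),a).
\]
Here we have composed with $\Phi_YR\to\sO_y$, which is bijective because it is Serre dual to the adjunction isomorphism.

Under these identifications $f\mapsto\varphi_Y\circ f$ becomes $g\mapsto\varphi_X\circ g\circ u$. The map $f\mapsto f\otimes q$ is an isomorphism which is natural in $a\in\sA$. By Yoneda's lemma it becomes $g\mapsto g\circ c$ for some $c\colon R(-1)\to L$ with $\Cone(c)\in{}^\perp\sA=\sE$. Put
\[
\sM_q=\Cone\bigl(w\cdot\pi^*u-\pi^*c\colon\ \pi^*R(-1)\to\pi^*L\bigr).
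\]
Applying $\Hom^\bullet(-,H_X)$ to this morphism gives \eqref{eTest}. Moreover $z^*\sM_q\simeq\Cone(c)$. Replacing $q$ by $\lambda q$ replaces $c$ by $\lambda c$.
\end{proof}

Finally, fix a countable algebraically closed field $k\subset\CC$ over which $X$, $Y$, the $E_i$ and the kernel of $\Phi_Y$ are defined. A complex point of a variety over $k$ is \emph{generic} if it lies in no proper closed subset defined over $k$. The group $\mathrm{Aut}(\CC/k)$ acts transitively on the generic points. As $k$ is countable, if an irreducible complex subvariety is contained in no proper closed subset defined over $k$, then its very general points are generic.

\section{A Lefschetz theorem and the correspondence attached to an embedding}\label{sLefschetz}

Let $\sE^\heartsuit$ be the category of vector bundles which are iterated extensions of the $E_i$. There are no homomorphisms between distinct $E_i$. Hence $\sE^\heartsuit$ is closed under kernels and cokernels in $\mathrm{Coh}(X)$, and its simple objects are the $E_i$ \cite[1.2]{Ringel}. It follows that $\sE$ consists of the complexes whose cohomology sheaves lie in $\sE^\heartsuit$.

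\begin{proposition}\label{pLefschetz}
Let $\sM\in\Db(W)$ with $z^*\sM\in\sE$, and let $F$ be a cohomology sheaf of $\sM$. Then there are an iterated extension $F^\natural$ of the bundles $\pi^*E_i$ and a morphism $F\to F^\natural$ which is an isomorphism near $X$.
\end{proposition}

\begin{proof}
\emph{Step 1: $F$ is locally free near $X$, and $F|_X\in\sE^\heartsuit$.}
By truncation and induction it suffices to treat $F=\mathcal H^d(\sM)$, where $d$ is the largest degree in which the cohomology is nonzero along $X$. Let $I$ be the ideal of $X$ and let $F[w]\subset F$ be the subsheaf killed by $I$. Then $F/IF=\mathcal H^d(z^*\sM)\in\sE^\heartsuit$, and $\mathcal H^{d-1}(z^*\sM)\in\sE^\heartsuit$ surjects onto $\mathcal{T}or_1(F,\sO_X)=F[w](-1)$.

Suppose that $F[w]\ne0$. By Krull's intersection theorem there is a largest $m\ge0$ with $F[w]\subset I^mF$. For $j<m$ the surjection
\[
w\colon(I^jF/I^{j+1}F)(-1)\to I^{j+1}F/I^{j+2}F
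\]
is injective, because $F[w]\subset I^{j+1}F$. So $I^mF/I^{m+1}F\simeq(F/IF)(-m)$, and we obtain a nonzero map
\[
\mathcal H^{d-1}(z^*\sM)\longrightarrow F[w](-1)\longrightarrow(F/IF)(-m-1).
\]
This contradicts (a). Thus $w$ is a nonzerodivisor on $F$, and since $F/IF$ is locally free on $X$, the claim follows.

\emph{Step 2: the completion $\widehat F$ along $X$ is an iterated extension of the completions of the $\pi^*E_i$.}
We prove this for every formal vector bundle whose restriction $A$ to $X$ lies in $\sE^\heartsuit$, by induction on the length of $A$. By (c) there is a composition factor $E_i$ of $A$ with no arrow to any composition factor of $A$. Then $E_i$ is a subobject of $A$, and $\Ext^1(E_i,A(-m))=0$ for all $m\ge0$. The obstructions to extending $E_i\to A$ over the infinitesimal neighbourhoods of $X$ lie in these groups, so it extends. The quotient is a formal vector bundle with restriction $A/E_i$.

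\emph{Step 3: algebraization.}
For a vector bundle $A$ on $X$, the comparison map from the cohomology of $\pi^*A$ to that of its completion is
\[
\bigoplus_{m\ge0}H^l(X,A(-m))\longrightarrow\prod_{m\ge0}H^l(X,A(-m)).
\]
It is always injective. It is bijective for $l=0$, because $\omega_X$ is big. By (b) it is bijective for $l=1$ if $A=E_i^\vee\otimes E_j$. By the five lemma, the comparison map is bijective on $H^0$ for every iterated extension of pulled-back bundles, and on $H^1$ for every iterated extension of the $\pi^*(E_i^\vee\otimes E_j)$.

Hence the extension classes in Step 2 are algebraic, and $\widehat F\simeq\widehat{F^\natural}$ for an iterated extension $F^\natural$ of the $\pi^*E_i$. Choose a presentation $\pi^*A_1\to\pi^*A_0\to F\to0$ with vector bundles $A_0,A_1$. The statement about $H^0$, applied to $\pi^*A_l^\vee\otimes F^\natural$, gives $\Hom(F,F^\natural)=\Hom(\widehat F,\widehat{F^\natural})$. So the formal isomorphism comes from a morphism $F\to F^\natural$.
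\end{proof}

By Lemma \ref{lOff}, $F\to F^\natural$ is an isomorphism outside a closed set of codimension at least two with finite image in $\Wc$. Consequently it fails to be an isomorphism exactly where $F$ is not locally free.

\begin{definition}
For $q\in W_Y^\circ$, let $P(q)\subset\Wc$ be the image under $\gamma$ of the locus where some cohomology sheaf of $\sM_q$ is not locally free.
\end{definition}

This is a finite set, which at this stage might be empty. The construction of $\sM_q$ is canonical, so
\begin{equation}\label{eEquiv}
P(\lambda q)=\lambda P(q),\qquad P(\sigma q)=\sigma P(q)\qquad(\lambda\in\CC^*,\ \sigma\in\mathrm{Aut}(\CC/k)).
\end{equation}
In particular, the points of $P(q)$ are algebraic over $k(q)$. Moreover the image of $P(q)$ in $\Xc$ depends only on $y=\pi(q)$. We denote it by $\overline P(y)$.

\begin{lemma}\label{lSupport}
Let $H$ be a Higgs object, $Z=\Supp H_X$, and $q\in W_Y^\circ$.
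\begin{enumerate}
\item If $P(q)\cap\gamma(Z^\circ)=\emptyset$, then $q\notin\Supp H_Y$.
\item Suppose that $P(q)\cap\gamma(Z^\circ)$ is a single generic point $p$, and that near $p$ the complex $H_X$ is a line bundle on a smooth curve. Then $q\in\Supp H_Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F_d=\mathcal H^d(\sM_q)$, and let $K_d$ and $C_d$ be the kernel and cokernel of $F_d\to F_d^\natural$. Then $\sM_q$ has a filtration whose factors, starting from the subobjects, are
\[
\dots,\ K_d[-d],\ C_d[-d-1],\ F_d^\natural[-d],\ K_{d+1}[-d-1],\ \dots
\]
We have $\RHom(F_d^\natural,H_X)=0$ since $\pi_*H_X\in\sA$. The other factors are supported in $\gamma^{-1}P(q)$. With Proposition \ref{pPoints} this gives (1).

In (2) only the summands of the $K_d$ and $C_d$ supported at $p$ contribute, and at least one of them is nonzero. For a nonzero sheaf $A$ supported at $p$ we have $\Ext^l(A,H_X)=0$ for $l\le0$ and $\Ext^1(A,H_X)\ne0$, because $H_X$ has depth one at $p$. Let $A[-e]$ be the last contributing factor. All earlier ones lie in degrees $\le e$, so $\Hom^{-e}(-,H_X)$ vanishes on them. Therefore $\Ext^1(A,H_X)$ injects into $\Hom^{1-e}(\sM_q,H_X)$.
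\end{proof}

\section{Higgs objects from curves}\label{sCurves}

A sheaf on a curve in $W$ is rarely orthogonal to all the $\pi^*E_i$. We show that it can be corrected along the zero section. By (b) and (c) we can choose integers $\nu_i\ge0$ such that, for $m\ge0$,
\begin{equation}\label{eNu}
\Ext^1(E_i,E_j(-m))\ne0\ \Longrightarrow\ \nu_i\ge\nu_j+m .
\end{equation}
Let $\nu$ be an upper bound for the $\nu_i$.

\begin{proposition}\label{pCorrection}
Let $\sG$ be a coherent sheaf on $W$ with complete support of dimension one, let $G=\pi_*\sG$, and let $a_0\ge1$. Assume that for all $i$
\[
\Hom(E_i,G)=0,\qquad\Ext^1(E_i,G(a))=0\quad\text{for }a\ge a_0 .
\]
Put $N=a_0+\nu$. Then there are a Higgs object $H$ and a triangle
\[
h\longrightarrow\sG\longrightarrow H_X
\]
in which $h$ is an iterated extension of $N$ objects of $z_*\Db(X)$. In particular $w^N$ acts as zero on $h$, and $H_X|_{W^\circ}\simeq\sG|_{W^\circ}$.
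\end{proposition}

\begin{proof}
For $b\in\Db(X)$ let $e(b)\to b\to t(b)$ be the triangle with $e(b)\in\sE$ and $t(b)\in\sA$. We first make an observation. Suppose that $\Hom^l(E_i,b)=0$ for all $i$ and all $l<d$. The lowest nonzero cohomology sheaf of $e(b)$ contains some $E_i$, so $e(b)$ lies in degrees $\ge d$ and $\Hom(E_i,\mathcal H^de(b))=\Hom^d(E_i,b)$. Suppose moreover that this space vanishes whenever $\nu_i<\mu$. Then all composition factors $E_i$ of $\mathcal H^de(b)$ have $\nu_i\ge\mu$. Indeed, by \eqref{eNu} with $m=0$, a composition series can be reordered so that the factors with $\nu_i<\mu$ come first.

Define
\[
Q_0=e(G),\qquad e_m=e(Q_m(-1)),\qquad Q_{m+1}=t(Q_m(-1)).
\]
We claim:
\begin{itemize}
\item[$(*_m)$] $Q_m$ is an iterated extension of objects $E_j(-a)[-d]$ with $a\ge0$ and $d\ge1$, where $a+\nu_j\ge m$ if $d=1$.
\end{itemize}
The observation gives $(*_0)$. Assume $(*_m)$. By (a), $\Hom^l(E_i,Q_m(-1))=0$ for $l\le1$. If $\Hom^2(E_i,Q_m(-1))\ne0$, then $\Ext^1(E_i,E_j(-a-1))\ne0$ for a factor with $d=1$, and so $\nu_i\ge\nu_j+a+1\ge m+1$. By the observation, $e_m$ is an iterated extension of objects $E_i[-d]$ with $d\ge2$, where $\nu_i\ge m+1$ if $d=2$. The triangle $Q_m(-1)\to Q_{m+1}\to e_m[1]$ gives $(*_{m+1})$.

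Let $\psi\colon G(-1)\to G$ be the action of $w$, and let $f_0\colon Q_0\to G$ be the canonical map. Since $G$ has one-dimensional support, $\Hom(e_m,G)=0$. So, given $f_m\colon Q_m\to G$, the map $\psi\circ f_m(-1)$ factors through some $f_{m+1}\colon Q_{m+1}\to G$. By $(*_N)$ and the choice of $a_0$ we have $\Hom(Q_N,G)=0$. Thus $f_N=0$.

Let $Q=\bigoplus_{m<N}Q_m$. Define $\psi_Q\colon Q(-1)\to Q$ by the maps $Q_m(-1)\to Q_{m+1}$, and by zero on the last summand. Then $f=(f_m)\colon Q\to G$ satisfies $f\circ\psi_Q=\psi\circ f(-1)$. It therefore induces a morphism
\[
h:=\Cone(w-\pi^*\psi_Q)\longrightarrow\Cone(w-\pi^*\psi)\simeq\sG
\]
whose push-forward to $X$ is $f$. As $\psi_Q$ is strictly triangular, $h$ is an iterated extension of the $z_*Q_m$. Finally, $\RHom(E_i,f)$ is an isomorphism, because this holds for $f_0$ and $Q_m\in\sA$ for $m\ge1$. Now apply Proposition \ref{pSpectral}(2) to the cone of $h\to\sG$.
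\end{proof}

\section{Mumford's argument and dominance of the correspondence}\label{sMumford}

Let $V$ be a smooth projective variety defined over $k$, and let $\partial$ be a derivation of $\CC$ over $k$. For a coherent sheaf $M$ on $V$, let $M^\partial$ be $M\oplus M$ with the following module structure. Functions defined over $k$ act diagonally, and $\lambda\in\CC$ acts by $(m,m')\mapsto(\lambda m+\partial(\lambda)m',\lambda m')$. This functor is exact, and the sequence $0\to M\to M^\partial\to M\to0$ defines a Kodaira--Spencer class
\[
\kappa_\partial\in\Ext^1(M,M)\qquad\text{for every }M\in\Db(V).
\]
One obtains $M^\partial$ by extending scalars to $\CC[\epsilon]/(\epsilon^2)$, applying a $k$-automorphism of this ring, and restricting scalars. Hence integral functors defined over $k$ preserve the classes $\kappa_\partial$.

Fix derivations $\partial_1,\dots,\partial_n$ and let $V\in\{X,Y\}$. For $F\in\Db(W_V)$ with complete support, let $\psi\colon\pi_*F\to(\pi_*F)(1)$ be the action of $w$, and put
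\[
\theta(F)=\tr\bigl(\psi\circ\kappa_{\partial_1}\circ\dots\circ\kappa_{\partial_n}\bigr)\in H^n(V,\omega_V)=\CC .
\]

\begin{lemma}\label{lTheta}
\begin{enumerate}
\item $\theta(H_X)=\theta(H_Y)$ for every Higgs object $H$.
\item $\theta$ is additive in triangles.
\item Let $p\in W^\circ$ with $\pi(p)$ generic. The $\partial_i$ can be chosen so that $\theta(\sO_p)\ne0$.
\item Let $D\subsetneq V$ be closed and defined over $k$. If $\Supp F\subset V\cup\pi^{-1}(D)$, then $\theta(F)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Both numbers are the Serre pairing in $\sA$ of $\varphi\in\Hom(a,\sT a)$ with $\kappa_{\partial_1}\cdots\kappa_{\partial_n}\in\Ext^n(a,a)$.

(2) A finite filtration of a complex of sheaves on $W_V$ by subcomplexes is preserved by $\psi$. By exactness of $M\mapsto M^\partial$, the classes $\kappa_\partial$ lift to the filtered derived category. The trace of a filtered morphism is the sum of the traces on the graded pieces \cite[V.3.7]{Illusie}. Every $F$ is represented by a bounded complex of coherent sheaves with complete support. Hence $\theta$ factors through the Grothendieck group of such sheaves.

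(3) Let $x=\pi(p)$, and let $x_1,\dots,x_n$ be \'etale coordinates at $x$ defined over $k$. Their values at $x$ are algebraically independent over $k$, so we can arrange $\partial_i(x_j(x))=\delta_{ij}$. Then the $\kappa_{\partial_i}$ form a basis of $\Ext^1(\sO_x,\sO_x)=T_xX$, and their product spans $\Ext^n(\sO_x,\sO_x)$. It pairs nontrivially with $\psi=p\ne0$ by Serre duality.

(4) We use (2) and induction on $\dim D$. For sheaves on the zero section we have $\psi=0$. So we may assume that $D$ is integral and that $F$ is a sheaf on the scheme $\pi^{-1}(D)$. Let $\rho\colon\widetilde D\to D\subset V$ be a resolution defined over $k$. Let $\widetilde F$ be the underived pull-back of $F$ to $\widetilde D\times_VW_V$, and let $M$ be its push-forward to $\widetilde D$, a coherent sheaf. The cone of $F\to\rho_*\widetilde F$ is supported over a smaller closed set defined over $k$, so $\theta(F)=\theta(\rho_*\widetilde F)$. The product of the $\kappa_{\partial_i}$ on $\rho_*M$ comes from $\Ext^n_{\widetilde D}(M,M)$. This group is zero because $\dim\widetilde D<n$.
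\end{proof}

\begin{proposition}\label{pDominant}
If $y\in Y$ is generic, then $\overline P(y)$ contains a generic point of $\Xc$.
\end{proposition}

\begin{proof}
Suppose not. Let $D\subsetneq\Xc$ be the smallest closed set defined over $k$ which contains $\overline P(y)$, and let $D_0=\overline P(y)\cap\Xc(k)$. By \eqref{eEquiv}, $D$ and $D_0$ are the same for all generic $y$.

Choose a finite morphism $\alpha\colon\Xc\to\PP^n$ and a hyperplane $\Pi\supset\alpha(D)$, both defined over $k$. As $n\ge2$, there is a $k$-point $\xi\in\Pi\setminus\alpha(D_0)$. Let $x\in X$ be generic and let $\ell$ be the line through $\xi$ and $\alpha(x)$. The curve $\alpha^{-1}(\ell)$ meets $D$ only in $\alpha^{-1}(\xi)$, which consists of $k$-points outside $D_0$. Therefore
\begin{equation}\label{eAvoid}
\alpha^{-1}(\ell)\cap\overline P(y)=\emptyset\qquad\text{for all generic }y .
\end{equation}

Choose $s\in H^0(X,\omega_X^m)$ with $s(x)\ne0$. The hypersurface $\{w^m=s\}$ is finite over $X$. It contains a complete integral curve $C$ which maps onto a component of $\alpha^{-1}(\ell)$ and passes through a point $p\in W^\circ$ over $x$. The degree of $\omega_X$ on $C$ is positive. Let $\Lambda$ be a sufficiently negative line bundle on the normalization of $C$, and let $\tilde p$ be a point over $p$. Proposition \ref{pCorrection} applies to the direct images of $\Lambda$ and $\Lambda(-\tilde p)$ and yields Higgs objects $H$ and $H'$. By Lemma \ref{lTheta}, for suitable derivations,
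\[
\theta(H_Y)-\theta(H'_Y)=\theta(H_X)-\theta(H'_X)=\theta(\sO_p)\ne0 .
\]

On the other hand, by \eqref{eAvoid} and Lemma \ref{lSupport}(1), the constructible set $\pi(\Supp H_Y\cap W_Y^\circ)$ contains no generic point. So it lies in a proper closed subset of $Y$ defined over $k$, and $\theta(H_Y)=0$ by Lemma \ref{lTheta}(4). In the same way $\theta(H'_Y)=0$, a contradiction.
\end{proof}

\section{Colliding curves and the degree of the correspondence}\label{sDegree}

The aim of this section is the following statement.

\begin{proposition}\label{pDegree}
Let $p,p'\in\Wc$ be generic, and put
\[
I=\{q\in W_Y^\circ\mid p,p'\in P(q)\}.
\]
Then $I=\emptyset$ if $p\ne p'$, and $|I|\le1$ if $p=p'$.
\end{proposition}

We will take a fixed curve through $p$ and a moving curve through $p'$, and compute the jump of $\RHom$ between the associated Higgs objects on both sides. Both objects contain the zero section in their support. To keep its contribution constant, we use curves which do not move near $X$ to high order.

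\begin{lemma}\label{lCurves}
Let $p\in W^\circ$ be generic. Fix a finite set $P\subset\Wc$, finitely many nonzero tangent vectors at $p$, and a complete curve $Z\subset W$, possibly empty, with $Z\cap X$ finite. For every large prime $m$ there are $s_1,\dots,s_n\in H^0(X,\omega_X^m)$, defined over $k$, such that the map
\[
g=(s_1/w^m,\dots,s_n/w^m)\colon\Wc\to\Aff^n
\]
has the following properties.
\begin{enumerate}
\item The scheme $\{s_1=\dots=s_n=0\}\subset X$ is finite, reduced and disjoint from $Z$.
\item $g(p'')\ne g(p)$ for all $p''\ne p$ in $P\cup\gamma(Z^\circ)$.
\item $dg$ kills none of the given tangent vectors.
\item For $t\ne0$ put $C_t=\{s_i=t_iw^m,\ i=1,\dots,n\}\subset W$. Then $C_{g(p)}$ is a smooth complete curve, possibly disconnected. It carries a line bundle satisfying the hypothesis of Proposition \ref{pCorrection}, with $a_0$ depending only on $X$ and the $E_i$.
\end{enumerate}
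\end{lemma}

\begin{proof}
For $m\gg0$ the system $|\omega_X^m|$ is free and embeds $\Xc$. So the functions $s/w^m$ separate tangent vectors at $p$, and they separate $p$ from all points except the $\zeta p$ with $\zeta^m=1$. The set $P\cup\gamma(Z^\circ)$ meets $\CC^*p$ in a finite set, so for a large prime $m$ it contains no such $\zeta p$ with $\zeta\ne1$. For each $p''$ the failure of (2) is then a condition of codimension $n\ge2$, and $p''$ varies in dimension at most one. Hence (1)--(3) hold for general $s_i$, and we can take them to be defined over $k$.

For $t\ne0$ the scheme $C_t$ is finite over $X$. The set in (1) is nonempty, and at its points $s_1,\dots,s_n,w$ are local coordinates on $W$. So $C_t$ is a smooth curve near $X$, and $g$ is dominant. Thus $g(p)$ is generic. It follows that $C=C_{g(p)}$ is a smooth curve which meets every proper closed subset of $W$ defined over $k$ in a finite set.

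Since $\omega_X$ is big, there are an integer $b$ and generic isomorphisms
\[
\sO(-b)^{\oplus r_i}\to E_i^\vee\to\sO(b)^{\oplus r_i}
\]
defined over $k$. Choose $b'$ such that $H^0(X,\omega_X^a)\ne0$ for $a\ge b'$. Let $\Theta$ be a line bundle on $C$ without cohomology, and put $\Lambda=\Theta(-b)$. Then $H^0(E_i^\vee\otimes\Lambda)\subset H^0(\Theta)^{\oplus r_i}=0$. The space $H^1(E_i^\vee\otimes\Lambda(a))$ is a quotient of $H^1(\Theta(a-2b))^{\oplus r_i}$, which vanishes for $a\ge a_0:=2b+b'$.
\end{proof}

From now on $N=a_0+\nu$, with $a_0$ as in Lemma \ref{lCurves}(4).

\begin{proof}[Proof of Proposition \ref{pDegree}]
We may assume that $I\ne\emptyset$.

\emph{Step 1: the correspondence near $I$.}
If $p\in P(q)$, then $p$ is algebraic over $k(q)$. Comparing transcendence degrees shows that $q$ is generic. By \eqref{eEquiv} there are a dense open $U\subset W_Y^\circ$ and a closed subscheme of $U\times\Wc$, finite \'etale over $U$, whose fibre over every generic $q''$ is $P(q'')$. Both are defined over $k$. Its components have dimension $n+1$, so $I$ is finite.

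Near $q\in I$, in the classical topology, this subscheme is a union of graphs of holomorphic maps to $\Wc$, one for each point of $P(q)$. Let $\beta_q$ and $\beta'_q$ be the ones with values $p$ and $p'$ at $q$. They are local isomorphisms, because $p$ and $p'$ are generic. Put $P=\bigcup_{q\in I}P(q)$.

\emph{Step 2: two Higgs objects.}
Apply Lemma \ref{lCurves} to $p$ and $P$. We obtain a map $g$, a curve $C\ni p$, and a line bundle $\sG$ on $C$. Proposition \ref{pCorrection} gives a triangle $h\to\sG\to H_X$.

Apply the lemma again to $p'$, $P$ and $Z=C$. As tangent vectors take generators of the tangent lines to the germs $\beta'_q\beta_q^{-1}(C)$, $q\in I$. Take $m\ge3N$. We obtain sections $s'_i$, a map $g'$, curves $C'_t$, and a line bundle on $C'_{g'(p')}$. This line bundle extends to a line bundle $\sG'$ on the smooth family of curves $\sC\subset W\times B$, where $\tau\colon(B,b_0)\to(\Aff^n\setminus0,g'(p'))$ is a suitable affine \'etale neighbourhood.

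For $l\le m$ we have
\[
\sC\cap\{w^l=0\}=Z_l\times B,\qquad Z_l=\{s'_1=\dots=s'_n=w^l=0\},
\]
and $Z_l$ is a disjoint union of copies of $\Spec\CC[w]/(w^l)$. After shrinking $B$ we can trivialize $\sG'(N)$ on $Z_m\times B$. This gives an exact sequence
\[
0\to\sG'\xrightarrow{\,w^N\,}\sG'(N)\to\sO_{Z_N}\boxtimes\sO_B\to0 .
\]
Proposition \ref{pCorrection} provides a morphism $h'\to\sG'|_{b_0}$. Since $w^N$ kills $h'$, it factors through $\sO_{Z_N}[-1]$. Consider the cone of the composite
\[
h'\boxtimes\sO_B\to\sO_{Z_N}[-1]\boxtimes\sO_B\to\sG' .
\]
At $b_0$ it is right orthogonal to the $\pi^*E_i$. After shrinking $B$ this holds everywhere, so the cone is $H'_X$ for a Higgs object $H'$ over $B$. By the octahedral axiom there is a triangle
\begin{equation}\label{eTriangle}
H'_X\to\sG'(N)\to h''\boxtimes\sO_B ,
\end{equation}
where the second map is induced by a fixed morphism $\sO_{Z_N}\to h''$ in $\Db(W)$.

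We regard $H$ as a constant family over $B$. Let $\widehat\sO$ be the completed local ring of $B$ at $b_0$. By Proposition \ref{pSpectral}(3),
\[
\mathsf M:=\Ext^\bullet(H_X,H'_X)\otimes\widehat\sO\simeq\Ext^\bullet(H_Y,H'_Y)\otimes\widehat\sO .
\]

\emph{Step 3: the torsion submodule of $\mathsf M$ is zero if $p\ne p'$, and cyclic if $p=p'$.}
The complex $\sF=\sHom(H_X,H'_X)$ is supported on the union of the closed sets $X\times B$ and $(C\times B)\cap\sC$. They are disjoint by Lemma \ref{lCurves}(1). Write $\sF=\sF_0\oplus\sF_1$ accordingly.

The scheme $\sC\cap(W^\circ\times B)=W^\circ\times_{\Aff^n}B$ is \'etale over $W^\circ$. So $\sF_1=\sHom(\sG,\sG')$ is a line bundle on the curve $C^\circ\times_{\Aff^n}B$, placed in degree $n$. This curve is proper over $B$. By Lemma \ref{lCurves}(2),(3), its fibre over $b_0$ is empty if $p\ne p'$, and is one reduced point if $p=p'$. The contribution of $\sF_1$ to $\mathsf M$ is accordingly zero or cyclic.

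It remains to show that the contribution of $\sF_0$ is free. The complex $\sF_0$ is an extension of shifts of $\sHom(h,H'_X)$ and $\sHom(\sG,h')\boxtimes\sO_B$, so $w^{2N}$ acts on it as zero. Let $K$ be the Koszul complex $\sO_W(-2N)\to\sO_W$ of $w^{2N}$. Then $\sF_0$ is a direct summand of $\sF\otimes K$.

We claim that $H'_X\otimes K$ is pulled back from $W$. The map of complexes $\sO_{Z_{3N}}\otimes K\to\sO_{Z_N}\otimes K$ kills the kernel of the differential, which is generated by $w^N$. So it factors through the truncation $J=\tau_{\ge0}(\sO_{Z_{3N}}\otimes K)$. The map $\sG'(N)\otimes K\to J\boxtimes\sO_B$ is a quasi-isomorphism, since both sides resolve $\sO_{Z_{2N}}\boxtimes\sO_B$. Now \eqref{eTriangle} proves the claim.

Hence the cohomology of $R\Gamma(\sF\otimes K)$ is free over $\sO(B)$, and that of its summand $R\Gamma(\sF_0)$ is projective.

\emph{Step 4: $\mathsf M$ has a direct summand which is a sum of $|I|$ nonzero torsion modules.}
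The support of $\sHom(H_Y,H'_Y)$ is
\[
\mathcal Y=(\Supp H_Y\times B)\cap\Supp H'_Y ,
\]
which is proper over $B$. Let $q\in I$. By Lemma \ref{lCurves}(2) and Lemma \ref{lSupport}(2) we have $(q,b_0)\in\mathcal Y$.

Let $(q'',b)\in\mathcal Y$ be close to $(q,b_0)$, with $q''$ generic. By Lemma \ref{lSupport}(1), $g$ takes the value $g(p)$ at some point of $P(q'')$, and $g'$ takes the value $\tau(b)$ at some point of $P(q'')$. By Lemma \ref{lCurves}(2) and continuity, these points are $\beta_q(q'')$ and $\beta'_q(q'')$. Thus
\[
\beta_q(q'')\in C,\qquad\tau(b)=g'(\beta'_q(q'')).
\]
Since $q$ is generic, the points with $q''$ generic are dense, in the classical topology, in every component of $\mathcal Y$ through $(q,b_0)$. So these conditions hold on all of $\mathcal Y$ near $(q,b_0)$. They define a smooth curve germ, which embeds in $B$ by our choice of tangent vectors.

Consequently $\mathcal Y$ has dimension at most one at $(q,b_0)$, and this point is isolated in its fibre over $B$. After base change to $\widehat\sO$, each point $(q,b_0)$ with $q\in I$ therefore lies on its own connected component of $\mathcal Y$, which is finite over $\widehat\sO$. Each of these components contributes a nonzero direct summand to $\mathsf M$. The summand has support of dimension at most $1<n$, so it is torsion.

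A cyclic module over a local ring is zero or indecomposable. Steps 3 and 4 therefore prove the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tMain}]
Assume first that $\dim Y=n$, and let $y\in Y$ be generic. By Proposition \ref{pDominant}, $\overline P(y)$ contains a generic point $x$.

This point is unique. Indeed, suppose that $x'$ is another one. By \eqref{eEquiv}, for a very general $q$ over $y$ the set $P(q)$ contains generic points of $\Wc$ over both $x$ and $x'$. This contradicts Proposition \ref{pDegree}.

The resulting map $y\mapsto x$ is injective. Indeed, suppose that $y$ and $y'$ both map to $x$, and choose a generic $p\in\Wc$ over $x$. By \eqref{eEquiv} there are $q$ over $y$ and $q'$ over $y'$ with $p\in P(q)\cap P(q')$. Proposition \ref{pDegree} gives $q=q'$.

The map commutes with $\mathrm{Aut}(\CC/k)$, so $x$ and $y$ have the same stabilizer. Taking fixed fields gives $k(x)=k(y)$. These are the function fields over $k$ of $X$ and $Y$, so $X$ and $Y$ are birational.

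If $\dim Y<n$, compose the embedding with the pull-back to $Y\times\PP^{n-\dim Y}$. This variety would be birational to $X$, which is impossible because $X$ is of general type.
\end{proof}

\section{The Barlow surface and other examples}\label{sBarlow}

Let $S$ and $L_1,\dots,L_{11}$ be as in the introduction. The surface $S$ is minimal of general type and simply connected, with $p_g=0$ and $K^2=1$. We write line bundles additively. We have $K\cdot L_i=1$ for $i=3,7$ and $K\cdot L_i=0$ otherwise. Following \cite{BBKS}, we call $L_3$ and $L_7$ squares and the other $L_i$ circles.

We use the following results of the computations in \cite{BBKS}, numbered as in the arXiv version. They are obtained there on $S_0$ and pass to small deformations by semicontinuity.
\begin{itemize}
\item[(B1)] $\Hom(L_i,L_j)=0$ for $i\ne j$, and $\Ext^1(L_i,L_j)=0$ if $L_i$ is a square (Lemma 6.3).
\item[(B2)] Let $i\ge j$. Then $\Hom(L_i,L_j-K)=0$. Moreover $\Ext^1(L_i,L_j-K)=0$, unless $L_i$ is a circle and $L_j$ a square (the matrix in the proof of Proposition 7.2).
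\item[(B3)] The $(-2)$-curves of $S$ are pairwise disjoint, and each $L_i-L_j$ has degree $0$ or $\pm1$ on each of them.
\end{itemize}
For (B3), Proposition 5.2 of \cite{BBKS} shows that the only effective roots on $S_0$ are four disjoint curves $\widetilde C_1^\pm,\widetilde C_2^\pm$. The intersection numbers in \cite[\S4]{BBKS} give $L_i\cdot\widetilde C_1^\pm\in\{0,1\}$ and $L_i\cdot\widetilde C_2^\pm\in\{0,-1\}$ for all $i$.

The remaining twists are handled by a vanishing theorem.

\begin{lemma}\label{lVanishing}
Let $\rho\in K^\perp$ satisfy $|\rho\cdot C|\le1$ for all $(-2)$-curves $C$. Then $H^1(S,\rho-lK)=0$ in each of the following cases:
\begin{enumerate}
\item $\rho^2\ge-2$ and $l\ge2$;
\item $\rho^2=-4$ and $l\ge4$;
\item $\rho^2=-4$, $l=3$, and $K-\rho$ is not effective.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\rho\cdot C=1$ for a $(-2)$-curve $C$. Then $\sO(\rho+C-lK)/\sO(\rho-lK)\simeq\sO_C(-1)$ has no cohomology, and $\rho+C$ satisfies the same hypotheses as $\rho$. As the $(-2)$-curves are disjoint, we may assume that $\rho\cdot C\le0$ for all of them. We have $(lK-\rho)^2>0$, so by Kawamata--Viehweg vanishing it suffices to show that $lK-\rho$ is nef.

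Let $C$ be an integral curve with $d=K\cdot C\ge1$, and write $C=dK+v$ with $v\in K^\perp$. Adjunction gives $-v^2\le d^2+d+2$. Since $K^\perp$ is negative definite,
\[
(\rho\cdot C)^2\le-\rho^2\,(d^2+d+2).
\]
If $\rho^2\ge-2$, the right side is less than $(2d+1)^2$, so $\rho\cdot C\le2d$. If $\rho^2=-4$ and $d\ge2$, it is less than $(3d+1)^2$, so $\rho\cdot C\le3d$. If $\rho^2=-4$ and $d=1$, then $\rho\cdot C\le4$, with equality only for $C=K-\rho$.
\end{proof}

\begin{proposition}\label{pTaut}
The sequence $(L_1,\dots,L_{11})$ is taut.
\end{proposition}

\begin{proof}
Condition (a) for $m=0$ is (B1). For $m\ge1$ the class $L_j-L_i-mK$ has negative degree, unless $m=1$, $L_i$ is a circle and $L_j$ is a square. In that case (B2) applies if $i>j$. If $i<j$, multiplying a nonzero section by a nonzero bicanonical form would give a nonzero element of $H^0(K+L_j-L_i)=\Ext^2(L_j,L_i)^\vee=0$.

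Write $L_j-L_i-mK=\rho-lK$ with $\rho\in K^\perp$. Riemann--Roch and exceptionality give the following values.
\[
\begin{array}{l|c|c}
(L_i,L_j)&l&\rho^2\\ \hline
\text{of the same kind}&m&0\text{ or }-2\\
\text{(square, circle)},\ i<j&m+1&-2\\
\text{(square, circle)},\ i>j&m+1&-4\\
\text{(circle, square)}&m-1&-2\text{ or }-4
\end{array}
\]
By (B3) and Lemma \ref{lVanishing}, condition (b) holds for $m\ge5$.

There is no arrow $i\to j$ with $i\ge j$ between bundles of the same kind. This follows from exceptionality for $m=0$, from (B2) for $m=1$, and from Lemma \ref{lVanishing}(1) for $m\ge2$.

There is no arrow from a square $L_i$ to a circle $L_j$ either. For $m=0$ use (B1). For $m\ge1$ and $i<j$ use Lemma \ref{lVanishing}(1). For $i>j$ use (B2) if $m=1$, and Lemma \ref{lVanishing}(2),(3) if $m\ge2$; here $K-\rho=L_i-L_j$ is not effective by (B1).

So every arrow goes from a circle to a square, or increases the index within one kind. This proves (c).
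\end{proof}

\begin{proof}[Proof of Theorem \ref{tBarlow}]
The condition is necessary by Theorem \ref{tMain} and Proposition \ref{pTaut}. Conversely, a smooth projective surface birational to the minimal surface $S$ is an iterated blow-up of $S$, and the pull-back functor is fully faithful. For the last statement, birational minimal surfaces of general type are isomorphic.
\end{proof}

\begin{corollary}
The conclusion of Theorem \ref{tMain} holds for the orthogonal complements of the following exceptional sequences:
\begin{enumerate}
\item the six line bundles of Alexeev and Orlov \cite{AO} on a Burniat surface with $K^2=6$;
\item $(\sO,L^{-1},L^{-2})$ on a fake projective plane with $K\equiv3L$, whenever this sequence is exceptional, as in \cite{GKMS};
\item $(\sO_X)$ on a smooth projective variety of dimension at least two with $\omega_X$ nef and big and $H^{>0}(X,\sO_X)=0$.
\end{enumerate}
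\end{corollary}

\begin{proof}
We show that $\Ext^{\le1}(E_i,E_j(-m))=0$ unless $i=j$ and $m=0$. In (2) and (3) this follows from exceptionality and Kawamata--Viehweg vanishing.

In (1) the case $m=0$ is proved in \cite[\S4]{AO}. The surface is a finite cover of the del Pezzo surface of degree six. Half the pull-back identifies the numerical lattices and the nef cones, and sends the anticanonical class to $K$. The $E_i$ correspond to $0$, the three conic classes and the two line classes \cite[\S\S2--4]{AO}. These have degree $0$ or $1$ on each of the six $(-1)$-curves. So $E_i$ and $K-E_j$ are nef, and $(K-E_j)^2\in\{6,2,1\}$. Hence $mK+E_i-E_j$ is nef and big for $m\ge1$, and Kawamata--Viehweg vanishing applies.
\end{proof}

\section{Conjectures}\label{sConj}

Tautness was used only in Section \ref{sLefschetz} and Proposition \ref{pCorrection}. We do not know how to remove it, but we expect that it is unnecessary for surfaces.

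\begin{conjecture}
Let $X$ be a surface of general type and let $\sA$ be the orthogonal complement of any exceptional sequence in $\Db(X)$. If $\sA$ admits a Fourier--Mukai embedding into $\Db(Y)$ for a smooth projective surface $Y$, then $Y$ is birational to $X$.
\end{conjecture}

The zero category embeds everywhere, so this includes the statement that such a sequence is never full. For sequences of line bundles that statement is proved in \cite{LZ}.

The bound on $\dim Y$ in Theorem \ref{tMain} cannot be dropped. The Barlow phantom occurs on $S\times\PP^1$, and also on the rational variety obtained by blowing up $\PP^5$ along $S$. For the applications to conic bundles proposed in \cite[\S8]{BBKS}, the next case to decide is the following.

\begin{question}
Does $\sA_S$ embed into the derived category of a smooth projective rational threefold?
\end{question}

\end{document}
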